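# A list of all 2D complex polynomial potentials of large degree with a polynomial integral of any order in the momenta

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study natural Hamiltonian systems in the plane whose potential is an arbitrary complex polynomial. We prove that there is an absolute constant $k_0$ with the following property. If the potential has degree at least $k_0$ and admits an additional polynomial first integral, of whatever order, then it admits one of order at most 2. These potentials form five explicit families. No homogeneity, reality or genericity is assumed.

## 1. Introduction

The system
$$H=\tfrac12(p_x^2+p_y^2)+V(x,y) \tag{1.1}$$
is Liouville integrable if it has a first integral independent of $H$. We take $V$ to be a polynomial with complex coefficients and ask when such an integral exists among the polynomials in $(x,y,p_x,p_y)$.

Extending a search by Hietarinta [2], Nakagawa and Yoshida [1] showed that homogeneous potentials of degree $k\ge5$ have no genuinely cubic or quartic integral. Their theorem has three restrictions. The order is at most 4, the potential is homogeneous, and its $x^{k-1}y$ term is assumed to vanish. The last one matters, since $(x+iy)^5(x-iy)^2$ has a genuinely quartic integral [8].

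Later work on integrals of arbitrary order rests mostly on the Morales–Ramis theorem [4]. Maciejewski and Przybylska [5] treated homogeneous potentials of degrees 3 and 4. Bostan, Combot and Safey El Din [6] computed necessary conditions up to degree 9, and Combot [7] settled the case of a multiple Darboux point. Combot, Maciejewski and Przybylska [9] introduced weighted dominant terms and classified the integrable monomials $(x+iy)^i(x-iy)^j$.

A non-homogeneous potential is usually studied through its part of highest degree [3]. Over $\mathbb C$ this can give no information. The part of highest degree may be $(x+iy)^k$, which is integrable and has no proper Darboux point. The weighted dominant term then involves unequal weights, and the Morales–Ramis table does not apply to it.

In this paper we remove all three restrictions for potentials of large degree. The main step is to factor the dominant part of the integral on the zero energy level. Its roots are algebraic solutions of an Abel equation, and a count of their poles shows that there are only two distinct roots, whatever the order of the integral.

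Section 2 recalls the known facts and states the result. Section 3 reduces it to four cases, which are settled in section 4. The list of potentials is in section 5.

## 2. The known facts and the new result

Put $z=(x+iy)/\sqrt2$, $w=(x-iy)/\sqrt2$, $u=\dot z$ and $v=\dot w$. The Hamiltonian and the time derivative become
$$H=uv+V(z,w),\qquad D=u\partial_z+v\partial_w-V_w\partial_u-V_z\partial_v .$$
Real polynomial potentials on the Minkowski plane are therefore included.

We call $V$ *integrable* if some polynomial $\Phi$ satisfies $D\Phi=0$ and $d\Phi\wedge dH\ne0$. The even and odd parts of $\Phi$ in $(u,v)$ are integrals, so, after squaring if necessary, we take $\Phi$ even. Integrability is preserved by translations, by $z\leftrightarrow w$, and by independent rescalings of $z$, $w$ and $V$.

Quadratic integrals are classical [3]. Let $A(z)$ and $B(w)$ have degree at most 2, with $A''=B''$, and put
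$$Q=Av^2+Bu^2+Kuv+C(z,w),\qquad K=A''zw-A'w-B'z. \tag{2.1}$$
Then
$$DQ=u(C_z-2BV_w-KV_z)+v(C_w-2AV_z-KV_w). \tag{2.2}$$
Some choice of $C$ makes this vanish exactly when the Bertrand–Darboux equation holds:
$$\mathcal B:=2AV_{zz}+3A'V_z-2BV_{ww}-3B'V_w=0 . \tag{2.3}$$
We call $V$ *separable* if (2.3) holds for some $(A,B)\neq(0,0)$.

We use two published theorems.

**Theorem 1** ([4]). *Let $U$ be an integrable homogeneous polynomial of degree $k\ge6$, and let $\nabla U(d)=d\ne0$ in the coordinates $(x,y)$. Then every eigenvalue of the Hessian at $d$ equals $p+kp(p-1)/2$ or $(k-1)/(2k)+kp(p+1)/2$ for some $p\in\mathbb Z$.*

**Theorem 2** ([9]). *For integers $i\ge j\ge0$, the potential $z^iw^j$ has an additional rational integral if and only if $j=0$, $j=1$, $j=i$ or $(i,j)=(5,2)$.*

The new result is the following.

**Theorem 3.** *There is an absolute constant $k_0$ such that every integrable complex polynomial potential of degree at least $k_0$ is separable.*

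The constant does not depend on the order of the integral. We do not compute its value. It is at least 8, since $z^5w^2$ is integrable and does not satisfy (2.3).

## 3. Reduction of theorem 3 to four cases

### 3.1. Leading forms

Give $z$ and $w$ positive rational weights. Let $U$ be the part of $V$ of highest weight, and suppose that $U$ involves both variables. Put
$$2\sigma=\operatorname{wt}(zwU),\qquad \operatorname{wt}u=\sigma-\operatorname{wt}w,\qquad \operatorname{wt}v=\sigma-\operatorname{wt}z .$$
These weights are positive. A subscript 0 denotes a leading form, so $H_0=uv+U$, and $D_0$ is the time derivative of $H_0$. The next two properties are standard (compare [3, 9, 10]).

**Property 1.** *If $V$ is integrable, then so is $U$.*

Indeed, $\Phi_0$ is an integral of $H_0$. If it depends on $H_0$, it vanishes on the irreducible hypersurface $H_0=0$, and by induction it equals $cH_0^j$. We then subtract $cH^j$ from $\Phi$ and repeat. The weight decreases, so the process stops.

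Fix $E$ such that $\Phi$ is not constant on $H=E$. The ring $\mathcal R=\mathbb C[z,w,u,v]/(H-E)$ is filtered by weight, with graded ring $\mathcal R_0=\mathbb C[z,w,u,v]/(H_0)$. The latter is a normal domain, since $H_0=0$ is singular in codimension at least 2.

**Property 2.** *The leading form $\Psi\in\mathcal R_0$ of $\Phi\in\mathcal R$ is nonzero, even and homogeneous of some weight $\mu>0$, and $D_0\Psi=0$.*

An edge of negative slope of the Newton polygon of $V$ gives a leading form
$$U=z^mw^lf(\xi),\qquad \xi=z^b/w^a,\qquad \operatorname{wt}z=1/b,\quad \operatorname{wt}w=1/a .$$
Here $a,b$ are coprime, and $f$ is a polynomial of degree $g\geq1$ with $f(0)\ne0$. The ends of the edge are $z^mw^l$ and $z^{m+gb}w^n$, where $n=l-ga$. We put
$$\alpha=(m+1)/b,\qquad \beta=(n+1)/a,\qquad\text{so that}\qquad 2\sigma=g+\alpha+\beta .$$

### 3.2. The four cases

Suppose that theorem 3 is false. Then there is a sequence of integrable, non-separable potentials with $\deg V\to\infty$. We pass to subsequences freely, and all limits and symbols $o$, $O$ refer to this sequence. Each $V$ has degree at least 2 in $z$ and in $w$, since otherwise (2.3) holds with $(A,B)=(1,0)$ or $(0,1)$.

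We claim that, after exchanging $z$ and $w$ if necessary, one of the following occurs.

**Case 1.** There is an edge with $a\le b$, $\sigma>\max(\alpha,\beta)$ and $a\sigma\to\infty$.

**Case 2.** There is an edge with $a\le b$, $\sigma>\max(\alpha,\beta)$, $l\ge2$, $a\sigma$ bounded and $b\to\infty$.

**Case 3.** There is an edge with $a=g=n=1$, $m\le5$ and $b\to\infty$.

**Case 4.** $V$ has degree $2n\to\infty$, and $U=(zw)^n$ for suitable weights.

To see this, let $(i_*,j_*)$ maximize $(i+1)(j+1)$ on the Newton polygon. The maximum exceeds $\deg V$, and every monomial $z^iw^j$ of $V$ satisfies
$$\frac{i+1}{i_*+1}+\frac{j+1}{j_*+1}\le2 . \tag{3.1}$$

Suppose first that $(i_*,j_*)$ is a vertex, with $i_*\ge j_*$. By (3.1), $j_*=0$ would make $V$ independent of $w$. Property 1 and theorem 2 leave $j_*=i_*$, which is case 4, and $j_*=1$. If $j_*=1$, then (3.1) gives $j\le2$, and $i\le(i_*-1)/2$ when $j=2$. So an edge joins the vertex $(i_*,1)$ to a vertex $(m,2)$, with $b=i_*-m\to\infty$. Theorem 2 gives $m\le5$, and this is case 3.

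Suppose next that $(i_*,j_*)$ is interior to an edge, with $a\le b$. Then $(i_*+1)/b=(j_*+1)/a=\sigma$, so $\sigma>\max(\alpha,\beta)$. Also (3.1) gives $\deg V\le2\sigma b$. Hence we are in case 1 or 2, unless $l=1$ and $b\to\infty$. If $l=1$, then $a=g=\beta=1$ and $\alpha<2$. Now (3.1) gives $j\le2$, and $i\le m-b$ when $j=2$. The edge joining $(m,1)$ to the row $j=2$ again belongs to case 3.

## 4. Details of the computations

### 4.1. The Abel equation of an edge

This subsection applies to cases 1–3. Put
$$X=\frac{bu}z,\quad Y=\frac{av}w,\quad s=\frac{X+Y}{X-Y},\quad \theta=\log\xi,\quad G=\alpha-\sigma+\frac{f'}f .$$
In sections 4.1 and 4.2, a prime on a function of $\xi$ means $d/d\theta$. The rational function $G$ has the nonzero values $G(0)=\alpha-\sigma<0$ and $G(\infty)=\sigma-\beta$.

On $uv=-U$ we have $D_0\theta=X-Y$ and $D_0\log(X/Y)=(\sigma-G)Y-(\sigma+G)X$. Orbits therefore satisfy
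$$2s'=(s^2-1)(Gs+\sigma),\qquad (\log w^a)'=(s-1)/2 . \tag{4.1}$$
Two solutions $s,\tilde s$ of the first equation satisfy
$$\frac{(s-\tilde s)'}{s-\tilde s}=\tfrac12\left[G(s^2+s\tilde s+\tilde s^2-1)+\sigma(s+\tilde s)\right]. \tag{4.2}$$

Using $uv=-U$, write $\Psi$ as a sum of even powers of $u$ and even powers of $v$, with polynomial coefficients. It is a Laurent polynomial in $\eta=Y/X=(s-1)/(s+1)$, so
$$\Psi=w^{a\mu}h(\xi)\,(s+1)^{-N/2}(s-1)^{-N'/2}\prod_i(s-s_i)^{n_i}.$$
The $s_i\not\equiv\pm1$ are distinct algebraic functions of $\xi$. If $N>0$, then $N$ is the order of $\Psi$ in $v$, and so $\mu\ge N\operatorname{wt}v$. The same holds for $N'$ and $u$.

Since $D_0\Psi=0$, every $s_i$ solves (4.1). None is constant, because $G$ is not. We call $s_i$ a *sheet* and $\gamma_i=n_i/\mu$ its *mass*. A *component* is a full set of conjugate sheets over $\mathbb C(\xi)$. Its sheets have equal masses.

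Put $\Gamma_-=N/(2\mu)$ and $\Gamma_+=N'/(2\mu)$. Compute $(\log\Psi)'=0$ with (4.2), which applies also to $\tilde s=\pm1$. The coefficients of $s^2$ and $s$ give
$$\Gamma:=\sum\gamma_i=\Gamma_++\Gamma_-,\qquad \sum\gamma_is_i=\Gamma_+-\Gamma_--\frac1G . \tag{4.3}$$
The bounds on $N$ and $N'$ read
$$2\Gamma_-\le\frac1{\sigma-1/b},\qquad 2\Gamma_+\le\frac1{\sigma-1/a}. \tag{4.4}$$
The order of the integral plays no further role.

**Local behaviour.** We compare leading terms of Puiseux series in (4.1), with $\theta$ centred at the point considered. Each uniqueness statement below follows from (4.2), whose right side determines the order of $s-\tilde s$.

(a) Where $\xi\ne0,\infty$ and $f\neq0$, no sheet equals $\pm1$. If also $G\ne0$, every sheet is $O(\theta^{-1/2})$, so the sum of the sheets of a component is regular there.

(b) At a zero of $f$ of multiplicity $\kappa$, a sheet tends to $1$, $-1$ or $0$. In the first two cases $s\mp1$ has order $\kappa$. At most one sheet tends to $0$. By (4.3), the total mass tending to $\pm1$ is at most $\Gamma_\pm$.

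(c) At $\xi=0$, a sheet satisfies $s-1\sim c\,\xi^\alpha$ with $c\neq0$, or it tends to $\sigma/(\sigma-\alpha)$. At most one sheet does the latter. We call it *special*, and write $\gamma_0$ for its mass, with $\gamma_0=0$ if it is absent.

At $\xi=\infty$ the possible limits are $\pm1$ and $-\sigma/(\sigma-\beta)$. If $\sigma>\beta$, then $s+1\sim c\,\xi^{-\beta}$, except for at most one special sheet, of mass $\gamma_\infty$, which tends to $-\sigma/(\sigma-\beta)$. In that case (4.3) gives
$$2(\sigma-\alpha)\Gamma_-=1-\alpha\gamma_0,\qquad 2(\sigma-\beta)\Gamma_+=1-\beta\gamma_\infty. \tag{4.5}$$
Combining this with (4.4), we get
$$\gamma_0\ge\frac{m}{(m+1)(\sigma-1/b)},\qquad \gamma_\infty\ge\frac{n}{(n+1)(\sigma-1/a)}. \tag{4.6}$$

(d) At a multiple zero of $G$, an unbounded sheet behaves as $-2/(\sigma\theta)$ or as $-\sigma/G$. At most one sheet does the latter. By (4.3) such a sheet exists and has mass $1/\sigma$.

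(e) At a simple zero of $G$, an unbounded sheet behaves as $-2/(\varrho\theta)$. Its *exponent* $\varrho$ is one of the two numbers $\rho,\rho'$ defined by
$$\rho+\rho'=\sigma,\qquad \rho\rho'=2G'.$$
(Up to normalization, these are Kovalevskaya exponents [11].) Two sheets can share the exponent $\rho$ only if $\rho'/\rho>1$. Taking residues in (4.3) gives
$$\sum_{\text{unbounded sheets}}\frac{\gamma_i}{\varrho_i}=\frac1{\rho\rho'} . \tag{4.7}$$
If $\rho$ is not real, (4.7) forces two sheets of mass $1/\sigma$. Otherwise let $\rho\le\rho'$, and call the zero a *node* if $\rho>0$ and a *saddle* if $\rho<0$.

At a node, (4.7) gives $\rho'\ge1/\Gamma$. When $a\le b$, (4.4) then gives
$$\rho\le\sigma-1/\Gamma\le1/a, \tag{4.8}$$
and the last inequality is strict if $a<b$.

At a saddle, exactly one sheet has exponent $\rho$, and its mass $\gamma$ satisfies $\gamma\rho'\ge1$. Since $\rho'=\sigma+|\rho|$, this gives
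$$\frac1{|\rho|}\le\frac{\gamma}{1-\sigma\gamma}\qquad\text{if }\sigma\gamma<1. \tag{4.9}$$

**Global relations.** The number of zeros of $G$ equals the number of distinct zeros of $f$, so it is at most $g<2\sigma$. Suppose that they are all simple. The residue theorem for $d\theta/G$ gives a weighted form of the relation of [5, 6]:
$$\sum_{G=0}\frac1{\rho\rho'}=\frac12\left(\frac1{\sigma-\alpha}+\frac1{\sigma-\beta}\right). \tag{4.10}$$
In cases 1 and 2 the right side is positive, so a node exists if the exponents are real.

Now apply the residue theorem to the sum of the sheets of one component, multiplied by $d\theta$. This gives
$$\sum_{\text{poles over }G=0}\frac1\varrho=\frac12\sum_{\text{sheets}}\big(s_i(0)-s_i(\infty)\big). \tag{4.11}$$

Finally, let $\sigma>\beta$. By (a)–(c), on a component with $r$ sheets the function $s$ takes the values $1$ and $-1$ at most $r(g+\alpha+\beta)=2\sigma r$ times in all. Hence it has **at most $\sigma r$ poles**.

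### 4.2. Case 1: there are only two sheets

Put $\varepsilon=1/(a\sigma)\to0$ and $\tau_i=\sigma\gamma_i$. The leading form $U=c(z-c'w)^k$ is treated in section 4.5, and we exclude it here.

**Step 1: every $\tau_i\le\frac12+O(\varepsilon)$.** By (b) and (4.4), this holds for any component that takes one of the values $\pm1$ at a zero of $f$.

Any other component is a single rational sheet, and its $\eta$ has no zeros or poles in $\mathbb C^*$. By (c), $\eta=c\,\xi^\alpha$ and $\alpha=\beta$ is an integer. Then (4.1) gives $G=(\alpha-\sigma)/s$. So $f$ has $\alpha$ distinct zeros, and the zeros of $G$ are nodes with exponents $\alpha$ and $\sigma-\alpha=g/2\ge\sigma/3$. By (4.8), $\rho=\alpha$, and hence $\alpha=a=b=1$. This is the excluded $U$.

It follows from (d) and (e) that all zeros of $G$ are nodes or saddles. By (4.6), $m,n\le1$, so $\alpha/\sigma$ and $\beta/\sigma$ are $O(\varepsilon)$. By (4.5), $\sigma\Gamma_\pm=\frac12+O(\varepsilon)$.

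**Step 2: $\Lambda:=\sum_{\rm nodes}1/\rho\ge\frac43-o(1)$.** By (4.4) and (4.8), every node has
$$\rho\le\tfrac12(1/a+1/b)+o(1).$$
This proves the claim for $a<b$. It even gives $\Lambda\ge\frac32-o(1)$ unless $(a,b)=(1,2)$.

If $a=b=1$, then $U$ is integrable and homogeneous of degree $k=2\sigma-2$. In polar coordinates $U=r^kF(\phi)$, we have $\theta=2i\phi$ and $G=F'/F$. A node is therefore a Darboux point with Hessian eigenvalue
$$1+\frac{F_{\phi\phi}}{kF}=1-\frac{2\rho\rho'}k<1 .$$
By theorem 1 this eigenvalue is $0$ or $(k-1)/(2k)$, so $\rho=1$ or $\rho=\frac12$.

Thus $\Lambda\ge2$, unless there is a single node and it has $\rho=1$. That node contributes $1/(\sigma-1)$ to (4.10), while $\alpha,\beta\ge1$. So $\alpha=\beta=1$ and there is no saddle. Then $f$ has only one distinct zero, which again gives the excluded $U$.

**Step 3: almost all the mass passes through every node.** At a node, let $J$ and $I$ be the total masses with exponents $\rho$ and $\rho'$. By (4.7), $J\rho'+I\rho=1$. Since $I<1/\sigma$, we have $J\ge1/\sigma$, and so
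$$\sigma(\Gamma-J)=O(\varepsilon). \tag{4.12}$$

Call a component *heavy* if all its sheets have exponent $\rho$ at every node, and *light* otherwise. By (4.12), light sheets have $\tau_i=O(\varepsilon)$.

Consider a component with $r$ sheets, each with $\tau_i=\tau$. At a given node, let $r_\rho$ of them have exponent $\rho$. Let $S\le\sigma r$ be the number of poles of the component with negative exponent. By (4.9) and (4.11),
$$\sum_{\rm nodes}\frac{r_\rho}\rho\le r(1+O(\varepsilon))+\frac S\sigma\,\frac\tau{1-\tau}. \tag{4.13}$$

For a light component the right side is $r(1+O(\varepsilon))$. Multiply by $\tau$ and sum over the light components. If $T$ is the sum of the $\tau_i$ over the light sheets, (4.12) gives
$$\Lambda\,(T-O(\varepsilon))\le T(1+O(\varepsilon)).$$
By step 2, $T=O(\varepsilon)$. Hence the $\tau_i$ of the heavy sheets sum to $1+O(\varepsilon)$.

**Step 4: there are exactly two heavy sheets.** For a heavy component, (4.13) reads
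$$S\ge\sigma r\,(\Lambda-1-O(\varepsilon))\,(1/\tau-1)>0 . \tag{4.14}$$
There are fewer than $2\sigma$ saddles, and each carries just one pole of negative exponent. Therefore
$$(\Lambda-1-O(\varepsilon))\sum_{\rm heavy}(1/\tau_i-1)\le2 .$$
By the Cauchy–Schwarz inequality and step 2, there are at most three heavy sheets. By step 1, there are at least two.

If there are three, then $\Lambda\to\frac43$ and each heavy $\tau_i\to\frac13$. Hence $(a,b)=(1,2)$. By (4.6), $m=0$, so $\alpha=\frac12$. Monodromy at $\xi=0$ permutes the sheets with $s-1\sim c\,\xi^{1/2}$ in cycles of even length. So one of the three heavy sheets is special, and $\sigma\gamma_0\to\frac13$.

Now (4.5) gives $1/(2\Gamma_-)=\sigma-\frac13+o(1)$, while $1/(2\Gamma_+)\ge\sigma-1$. By (4.8), $\rho\le\frac23+o(1)$. This contradicts $\Lambda\to\frac43$.

So there are two heavy sheets $s_1,s_2$, and $\tau_1,\tau_2\to\frac12$.

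**Step 5: there are no other sheets.** At a zero of $f$, (4.3) gives $\tau_1s_1+\tau_2s_2=O(\varepsilon)$. By (b), $s_1+s_2=0$ there. The rational function $G(s_1+s_2)$ thus has no poles, so it is a constant $-\mu_*$.

Let $\gamma_1\le\gamma_2$. Subtract $\gamma_1$ from the masses of $s_1$ and $s_2$, and leave the other masses unchanged. The new masses $\tilde\gamma_i\ge0$ satisfy
$$\sum\tilde\gamma_is_i=\text{const}-\tilde\mu/G,\qquad \tilde\mu=1-\gamma_1\mu_* .$$
The residue at a node shows that $\tilde\mu\ge0$.

By (4.14), the component of $s_1$, whose new mass is zero, has a negative exponent at some saddle. Any other unbounded sheet there has a positive exponent, while $\rho\rho'<0$. The residue at this saddle shows that $\tilde\mu\le0$.

Hence $\sum\tilde\gamma_is_i$ is constant. Since $s_i(0)-s_i(\infty)\ge2$ for every sheet, all $\tilde\gamma_i$ vanish.

Thus $s_1$ and $s_2$ are the only sheets, and they have a common multiplicity $\nu$. Evaluating (4.3) at a zero of $f$ gives $N=N'=2\nu$.

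### 4.3. Case 1: construction of the quadratic integral

The highest terms of $D_0\Psi=0$ show that the coefficient of $v^{2\nu}$ in $\Psi$ depends only on $z$, and that of $u^{2\nu}$ only on $w$. Both are monomials, by homogeneity. Their ratio is the $\nu$th power of a rational function. So, up to a constant factor,
$$\Psi=Q_0^\nu,\qquad Q_0=z^ev^2+c\,w^{e'}u^2+C_0(z,w),$$
with integers $e,e'\ge0$ and $c\ne0$. By normality, $Q_0\in\mathcal R_0$.

By (4.5), $\operatorname{wt}Q_0=2(\sigma-\alpha)+j\alpha$ with $j\in\{0,1\}$. Hence $e=2-(2-j)(m+1)$. So $e\le1$, and $e=0$ if $m\geq1$. The same holds for $e'$ and $n$.

**Lemma 1.** *Let $R\in\mathcal R_0$ be homogeneous of positive weight. If $Q_0$ divides $D_0R$, then $Q_0$ divides $R$.*

*Proof.* On each component of the divisor $zwuv=0$, one of the terms $z^ev^2$ and $w^{e'}u^2$ survives, by the remark just made on $e$ and $e'$. So $Q_0$ vanishes identically on none of these components. Elsewhere its zeros are $s=s_1$ and $s=s_2$. Thus the divisor of $Q_0$ is reduced.

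By (4.14), each of its components contains an open family of orbits that approach a saddle with exponent $\rho<0$. Along these orbits, (4.1) gives $w^a\sim\text{const}\cdot\theta^{1/|\rho|}$, while $\xi$ has a finite nonzero limit and $\eta\to1$. All four weights are positive, so the orbits tend to the origin of phase space.

Now $R$ is constant along these orbits and vanishes at the origin. Hence it vanishes on every component of $Q_0=0$, and normality finishes the proof. ∎

We now take an approximate root of $\Phi$, in the spirit of [12]. Normalize $\Phi$ so that $\Psi=Q_0^\nu$. Consider all representations
$$\Phi=P(Q)+R\quad\text{in }\mathcal R,$$
where $Q$ has leading form $Q_0$ and $P$ is a monic polynomial of degree $\nu$. Choose one for which $R$ has least weight.

Suppose that $R\ne0$, and write $R_0=Q_0^jR_1$ with $Q_0\nmid R_1$. Then $j<\nu$. If $j=\nu-1$, adding a lift of $R_1/\nu$ to $Q$ lowers the weight of $R$. So $j\le\nu-2$.

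We have $DR=-P'(Q)\,DQ$. Therefore $D_0R_0=Q_0^jD_0R_1$ is either zero or divisible by $Q_0^{\nu-1}$. In both cases $Q_0$ divides $D_0R_1$. By lemma 1, $R_1$ is a constant. But then $R_1Q^j$ can be absorbed in $P$, which contradicts minimality.

Hence $R=0$, and so $DQ=0$ in $\mathcal R$. Replace $Q$ by its even part. Its weight is at most $2\sigma$, so
$$Q=Av^2+Bu^2+C$$
with polynomial coefficients. The cubic terms of $DQ=0$ give $A=A(z)$ and $B=B(w)$. These are nonzero, of degrees $e,e'\le1$.

The polynomial $Q+K(H-E)$ has the form (2.1). By (2.2) its derivative is linear in $(u,v)$, and this derivative vanishes on $H=E$. It therefore vanishes identically. Thus $V$ is separable, a contradiction.

### 4.4. Cases 2 and 3

In case 2 we have $2a\sigma=l+1+a\alpha$, so we may fix $a$, $g$, $n$ and $l$. Also $a\sigma\geq\frac32$. Property 1 and theorem 2, applied to the vertex $(m,l)$, show that $m$ is bounded.

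In both cases, then, $\alpha\to0$, the denominator of $\alpha$ tends to infinity, and $\Gamma$ is bounded by (4.4). A component containing a sheet with $s-1\sim c\,\xi^\alpha$ has at least as many sheets as that denominator. So all masses are $o(1)$, with one possible exception. This is a rational sheet $s_*$ that is special at $\xi=0$. Let $\gamma_*$ be its mass, with $\gamma_*=0$ if it is absent.

**Case 3.** Here $\beta=2$ and $\sigma\to\frac32$, and $G$ has a single zero. By (4.10), $\rho\rho'\to-\frac32$. So this zero is a saddle, with $\rho\to(3-\sqrt{33})/4$.

The sheet with exponent $\rho$ has mass at least $1/\rho'$, so it is $s_*$. By (4.11),
$$1/\rho=\tfrac12\big(s_*(0)-s_*(\infty)\big).$$
Here $s_*(0)\to1$, while $s_*(\infty)$ tends to $1$, $-1$ or $3$. The right side has an integer limit and the left side has an irrational one. Case 3 is impossible.

**Case 2.** If $s_*$ takes the value $-1$ at a zero of $f$, then $\gamma_*\le\Gamma_-$ by (b).

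Suppose that $n\ge1$. By (4.6), $\gamma_\infty$ does not tend to zero, so $s_*$ is special at $\infty$. It must then take the value $-1$ at a zero of $f$. This gives $\gamma_\infty\le\Gamma_-$, which contradicts (4.4) and (4.6) because $a<b$. Hence $n=0$ and $\beta=1/a$.

There are now two possibilities:

(i) $\gamma_*\le\Gamma_-$;

(ii) $s_*$ takes the value $-1$ only at $\infty$. It then has degree $\beta$, so $a=1$ and $s_*$ is a Möbius function.

In neither case is there a sheet of mass $1/\sigma$ with a multiple pole, and there are never two sheets of that mass. By (d) and (e), all zeros of $G$ are nodes or saddles.

Sum (4.11), weighted by the masses, over all components other than $s_*$. The right side is $\Gamma-\gamma_*+o(1)$. On the left, nodes contribute non-negative terms. By (4.9), the boundedly many saddles contribute at least $-o(1)$. Using (4.7), we find that every node satisfies
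$$\frac1{\rho\rho'}-\frac{\gamma_*}{\varrho_*}\le\Gamma-\gamma_*+o(1). \tag{4.15}$$
Here $\varrho_*$ is the exponent of $s_*$, and that term is omitted if $s_*$ is bounded at the node.

In case (ii), (4.11) shows that the only pole of $s_*$ has $\varrho_*\to1$. Since $\sigma\ge\frac32$, it lies at a node, where $\rho\rho'=\sigma-1+o(1)$. Then (4.15) and (4.4) give
$$\frac1{\sigma-1}\le\frac12\left(\frac1\sigma+\frac1{\sigma-1}\right)+o(1).$$
This is false, since $\sigma$ is bounded.

In case (i), take any node. Since $\varrho_*\ge\rho$ and $\rho\le1$, (4.15) implies
$$\frac1\rho\left(\frac1{\rho'}-\Gamma_-\right)\le\Gamma_++o(1).$$
Let $p=\lim\rho/\sigma$ and $q=\lim1/(a\sigma)$, so that $0<q\le\frac23$. By (4.4), the last inequality forces $p>0$. Using $\sigma\le a\sigma$, it also gives
$$q(1-q)\le\frac{p(1-p)}{1+p}. \tag{4.16}$$
On the other hand, $1/\rho'\le\Gamma$ and (4.4) give $q\ge2p/(1+p)$.

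The left side of (4.16) is concave in $q$. At $q=2p/(1+p)$ it equals $2p(1-p)/(1+p)^2$, which exceeds the right side. At $q=\frac23$ it equals $\frac29$, while the right side is at most $3-2\sqrt2<\frac29$. So (4.16) fails on the whole interval, and case 2 is impossible.

### 4.5. The leading forms $x^k$ and $(zw)^n$

The following algebraic version of Poincaré's perturbation argument is proved in the appendix.

**Lemma 2.** *Let $V$ be integrable, and let $Q$ be an even polynomial with $DQ\ne0$. Suppose that $Q_0$ is an integral of $H_0$ independent of $H_0$, and that every even rational integral of $H_0$ lies in $\mathbb C(H_0,Q_0)$. Then $(DQ)_0=D_0F$ for some rational function $F$.*

**The form excluded in section 4.2.** After rescaling, $U=x^k$ in the coordinates (1.1). Take $Q=\frac12p_y^2+V(0,y)$, so that $Q_0=\frac12p_y^2$ and
$$DQ=-p_y\big(V_y(x,y)-V_y(0,y)\big).$$
This is nonzero because $V$ is not separable. As a polynomial in $y$, its leading form has leading coefficient $c\,p_yx^i$ with $1\le i\le k-2$.

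On the curve $\frac12p_x^2+x^k=\text{const}$, the forms $x^jdx/p_x$ with $0\le j\le k-2$ are linearly independent modulo exact forms. In particular, $y$ is a primitive of the non-exact form $p_y\,dx/p_x$.

The standard facts on adjoining a primitive [13] give two conclusions. First, the rational integrals of $H_0$ lie in $\mathbb C(H_0,p_y)$, so lemma 2 applies. Second, the equation $(DQ)_0=D_0F$ requires $x^idx/p_x$ to be a constant multiple of $dx/p_x$ modulo exact forms. This is impossible, which completes case 1.

**Case 4.** Put $L=zv-wu$. By Bertrand's theorem [14], the apsidal angle of $(zw)^n$ is not constant, so the tori with dense orbits are dense in an open set of real phase space. Generic complex levels of $(H_0,L)$ are irreducible. Hence the rational integrals of $H_0$ lie in $\mathbb C(H_0,L)$.

**Lemma 3.** *Let $n\ge4$, $i\ge j\ge0$ and $i+j\le2n$. If $z^iw^j=D_0F$ with $F$ rational, then $i=n$ and $j\in\{n-1,n-2\}$.*

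*Proof.* Put $d=i-j$, $h=(i+j)/2\le n$, $\zeta=zw$ and $E=H_0$. Then
$$\dot\zeta^2=\varphi(\zeta):=L^2+4E\zeta-4\zeta^{n+1},\qquad D_0\log(z/w)=-L/\zeta .$$
After adding an integral to $F$, we may assume that it transforms under rotations as $z^iw^j$ does. So
$$F=(z/w)^{d/2}\big(P(\zeta)+S(\zeta)\dot\zeta\big),$$
with coefficients in $\mathbb C(E,L)$. A pole at a finite $\zeta\ne0$ would persist in $D_0F$. Hence $P$ and $S$ are finite sums of powers $\zeta^e$ with $e\in d/2+\mathbb Z$. They satisfy
$$P_\zeta=\frac{dL}{2\zeta}S,\qquad \varphi S_\zeta+\tfrac12\varphi_\zeta S-\frac{dL}{2\zeta}P=\zeta^h .$$

If $d=0$, the left side of the second equation maps $S=\zeta^e$ to
$$eL^2\zeta^{e-1}+2(2e+1)E\zeta^e-2(2e+n+1)\zeta^{e+n}.$$
So $S$ has neither negative nor positive exponents. A nonzero constant $S$ produces two terms, so there is no solution.

If $d>0$, eliminating $S$ gives $\mathcal TP=\frac12dL\,\zeta^h$, where
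$$\mathcal T\zeta^e=L^2\left(e^2-\tfrac14d^2\right)\zeta^{e-1}+2e(2e+1)E\zeta^e-2e(2e+n+1)\zeta^{e+n}.$$
Write $P=\sum P_e\zeta^e$. The highest term of $\mathcal TP$ shows that all exponents of $P$ are at most $0$. The lowest term then shows that the least exponent is $-d/2\geq-n$.

For $-d/2\le e\le-1$, the coefficient of $\zeta^e$ gives
$$L^2\left((e+1)^2-\tfrac14d^2\right)P_{e+1}=-2e(2e+1)E\,P_e .$$
Therefore $P_e\ne0$ for every admissible $e$ with $-d/2\le e<0$.

Each such $e\ge-2$ contributes a nonzero term $\zeta^{e+n}$ to $\mathcal TP$, and nothing else can cancel it. If $d\ge3$, there are two such terms, which is impossible. So $d\in\{1,2\}$ and $h=n-d/2$. ∎

In (2.1), take $A=z^2+a_1z+a_0$ and $B=w^2+b_1w+b_0$. Choose the four constants so that $\mathcal B=\sum\mathcal B_{ij}z^iw^j$ has least weight. This polynomial is nonzero, has degree at most $2n$, and has lower weight than $U$.

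By (2.2), we can choose $C$ so that $Q_0=L^2$ and
$$DQ=-L\sum\frac{\mathcal B_{ij}}{i+j+2}\,z^iw^j .$$
By lemma 2, the leading form of this sum is $D_0$ of a rational function. The same holds for each of its monomials, since rotations act on them by distinct characters.

By lemma 3 and the symmetry $z\leftrightarrow w$, the leading form of $\mathcal B$ is a combination of
$$z^{n-1}w^n,\quad z^{n-2}w^n,\quad z^nw^{n-1},\quad z^nw^{n-2}.$$
Up to nonzero factors, these are the leading forms of the derivatives of $\mathcal B$ with respect to $a_1$, $a_0$, $b_1$ and $b_0$. So the weight of $\mathcal B$ can be lowered, a contradiction.

All four cases are impossible, and theorem 3 is proved. ∎

## 5. A list of integrable polynomial potentials of large degree

It remains to solve (2.3) in polynomials. Up to translations, rescalings and $z\leftrightarrow w$, the pair $(A,B)$ is one of
$$(1,0),\quad(z,0),\quad(1,1),\quad(z,w),\quad(z,\tfrac14),\quad(z^2-c,\ w^2-c'),\qquad c,c'\in\{0,1\}.$$

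For $A=z$, the operator $2A\partial_z^2+3A'\partial_z$ maps $z^i/(2i+1)!$ to $\frac12z^{i-1}/(2i-1)!$. For $A=z^2-c$, it has distinct eigenvalues $2n(n+2)$. Its eigenfunctions $P_n^{(c)}$ are $z^n$ for $c=0$, and the Chebyshev polynomials of the second kind for $c=1$.

Up to the same transformations, a complex polynomial of degree at least $k_0$ therefore has an additional polynomial integral if and only if it belongs to one of the following families. All sums are finite, $f$ and $g$ are polynomials, and the $c_n$ are constants.

- **Linear in an isotropic coordinate:**
$$V=f(w)\,z+g(w).$$
- **Cartesian:**
$$V=f(z+w)+g(z-w).$$
- **Parabolic:**
$$V=\sum_nc_n\sum_{i+j=n}\frac{z^iw^j}{(2i+1)!\,(2j+1)!}.$$
- **Semi-hyperbolic:**
$$V=\sum_nc_n\sum_{2i+j=n}\frac{z^iw^j}{(2i+1)!\,j!}.$$
- **Polar, elliptic and their intermediate degeneration:**
$$V=\sum_nc_nP_n^{(c)}(z)\,P_n^{(c')}(w),\qquad c,c'\in\{0,1\}.$$

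In each family, (2.1) supplies the integral. So a polynomial potential whose simplest additional polynomial integral has order 3 or more must have degree less than $k_0$.

Theorem 3 says nothing about degrees below $k_0$, and it does not replace the result of [1] there. We leave open the least value of $k_0$ and the list of exceptions below it.

## Appendix. Proof of lemma 2

Extend weights and leading forms to rational functions by taking quotients. Start with $R=\Phi$. Whenever $R_0$ is an integral of $H_0$, write $R_0=\phi(H_0,Q_0)$ with $\phi$ rational and weighted-homogeneous, and subtract $\phi(H,Q)$ from $R$.

At every stage $\Phi=\chi(H,Q)+R$, with $\chi$ rational and $R$ even, and
$$DR=-\chi_Q(H,Q)\,DQ. \tag{A.1}$$
The weight of $R$ decreases within a discrete set. Also $R\neq0$, since otherwise (A.1) would make $\Phi$ a function of $H$.

Suppose that the process never stops, so that $\operatorname{wt}R\to-\infty$. If $\chi_Q$ is always zero, then $d\Phi\wedge dH=dR\wedge dH$ has arbitrarily low weight and must vanish, which is false. Otherwise the leading form of $\chi_Q(H,Q)$ is nonzero and fixed from some stage on. Then the right side of (A.1) has fixed weight, while the weight of the left side tends to $-\infty$. This is also impossible.

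Hence at some stage $D_0R_0\ne0$. Taking leading forms in (A.1) gives $(DQ)_0=D_0F$ with $F=-R_0/(\chi_Q(H,Q))_0$, because the denominator is an integral of $H_0$. ∎
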